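\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand\ZZ{{\mathbb Z}}
\newcommand\RR{{\mathbb R}}
\newcommand\EE{{\mathbb E}}
\newcommand\cF{{\mathcal F}}
\newcommand\cH{{\mathcal H}}
\newcommand\cM{{\mathcal M}}
\newcommand\cS{{\mathcal S}}
\newcommand\ii{\mathbf{i}}
\newcommand\dg{\mathrm{d}}
\newcommand\Ent{\operatorname{Ent}}

\title[Entropy and limit shape of perfect matchings]{A sharp entropy bound for perfect matchings on planar bipartite graphs, and limit shapes without periodicity}
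\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dimer partition function of every planar bipartite graph satisfies
$\log Z\geq\sum_e[p_e\log w_e+\frac1\pi\Lambda(\pi p_e)]$, where $w$ are the edge weights, $p$ is any fractional perfect matching, and $\Lambda$ is the Lobachevsky function. Thus the entropy that governs limit shapes is a lower bound in finite volume, with no error term and no periodicity. It follows that the hexagonal and square lattices give the least exponential growth rates of the number of perfect matchings among planar bipartite graphs of degree 3 and 4. We also bound the Kashaev invariants of an alternating knot by powers of its determinant. On rail-yard graphs we prove a matching upper bound. This gives the limit shape for arbitrary LR and sign sequences, arbitrary non-periodic weights, and arbitrary partitions on both boundaries.
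\end{abstract}

\maketitle

\section{Introduction}

A perfect matching of a graph is a set of edges that covers every vertex once. Given positive edge weights, the dimer model picks a perfect matching with probability proportional to the product of its weights. The normalizing sum $Z$ is the partition function. On a planar bipartite graph $Z$ is a determinant \cite{Kas}, and each matching is encoded by a height function.

On a large piece of a periodic lattice, the rescaled height function concentrates around a limit shape which maximizes an entropy functional \cite{CKP,KOS,KO}. Much finer results are now available in the periodic setting; see for instance \cite{AH,BBG,Hu}. For the square and hexagonal lattices, and more generally for periodic isoradial graphs \cite{Ke,dT}, the entropy is a sum of Lobachevsky functions of the edge probabilities. These formulas are derived on a torus, and they describe a finite region only up to an error $o(\text{area})$. An extension to quasi-periodic weights on a periodic graph is studied in \cite{BBS}.

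Rail-yard graphs \cite{BBCCR} carry one weight and one of four types in each column, and nothing in their definition is periodic. Their partition functions include all skew Schur polynomials. Limit shapes on these graphs were found for piecewise periodic data by Li and Vuleti\'c \cite{LV} when both boundary partitions are empty, and by Li \cite{Li} when the right one is empty; see also \cite{BL}. In \cite{Li}, either the left partition is a staircase, or it consists of finitely many blocks and the weights are exponentially far apart. These are cases in which the Schur polynomial factorizes, exactly or approximately. Random weights on the Aztec diamond are treated in \cite{BPZ}. For general weights and boundary partitions there is neither a product formula nor a torus, and one needs a different way to count.

A separate line of work gives lower bounds for $Z$ on all bipartite graphs. Voorhoeve \cite{Vo} showed that a cubic bipartite graph with $2n$ vertices has at least $(4/3)^n$ perfect matchings. Schrijver \cite{Sch} extended this to every degree, and Gurvits \cite{Gu} deduced that the Bethe approximation is always a lower bound. These bounds are sharp on graphs that look locally like trees. On planar lattices they lose an exponential factor, so they cannot detect limit shapes.

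In this paper we prove the planar counterpart of these bounds. For every planar bipartite graph, all weights $w_e>0$ and every fractional perfect matching $p$,
\begin{equation}\label{main}
\log Z\ \geq\ \sum_{e}\Big[p_e\log w_e+\frac1\pi\Lambda(\pi p_e)\Big],
\qquad \Lambda(\theta)=-\int_0^\theta\log(2\sin s)\,ds.
\end{equation}
On a region of the hexagonal lattice with unit weights, the right side is the entropy functional of Cohn, Kenyon and Propp \cite{CKP}, evaluated on a piecewise linear height function. So one half of their variational principle holds exactly, and it holds on every planar bipartite graph. We are not aware of an earlier statement of \eqref{main}. The inequality and its proof have the following consequences.
\begin{itemize}
\item A planar cubic bipartite graph with $2n$ vertices has at least $(1.3813\ldots)^n$ perfect matchings. The constant is that of the hexagonal lattice, and it is optimal.
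\item The Kashaev invariants of an alternating knot satisfy $|\langle\mathcal K\rangle_N|\leq\det(\mathcal K)^{N-1}$. Hence the volume conjecture \cite{Ka} implies the Vol-Det conjecture of \cite{ChKP} for knots, in its non-strict form. We do not prove either conjecture.
\item On every rail-yard graph, \eqref{main} is asymptotically an equality, and the height function concentrates around the maximizer of the right side. The estimates are uniform in the column types and in both boundary partitions, and depend only logarithmically on the range of the weights. We do not study the frozen boundary of this limit shape.
\end{itemize}

To prove \eqref{main} we expand $Z^k$ as a sum over edge colorings with $k$ colors. Planarity lets us attach a phase to each coloring in such a way that the sum of the phases is an explicit product of sines. The triangle inequality then bounds the number of colorings from below, and $\Lambda$ appears as $k\to\infty$.

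The algebraic ingredients come from the theory of webs. The sum of phases is a version of the state sum of Murakami, Ohtsuki and Yamada \cite{MOY} for $\mathfrak{sl}_k$ at level one. We evaluate it with ladder operators, as in the skew Howe duality of Cautis, Kamnitzer and Morrison \cite{CKM}. The link between webs and $k$-fold dimer covers is developed in \cite{DKS}. Related identities for powers of determinants appear in the work of Glynn \cite{Gl} and of Huynh and L\^e \cite{HL}. Our proof does not depend on these results.

Section \ref{sect:bk} fixes the notation. Section \ref{sect:lb} proves \eqref{main} and the first two consequences; its main results are Theorems \ref{tcol} and \ref{tmain}. Section \ref{sect:ls} treats rail-yard graphs; its main results are Theorems \ref{tls} and \ref{tsl}. Appendix \ref{sect:AA} collects the properties of $\Lambda$ that we use.

\section{Background}\label{sect:bk}

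In this section we introduce the functional in \eqref{main}, and express it on rail-yard graphs in terms of height functions. We write $[i..j]=[i,j]\cap\ZZ$. The letters $c$ and $C$ denote positive absolute constants whose values may change from line to line.

\subsection{Perfect matchings and fractional matchings}

All graphs are finite and may have multiple edges. Let $G=(V,E)$ be bipartite, with $n$ white and $n$ black vertices, and let $w:E\to(0,\infty)$. For a perfect matching $M$ put
\[
w(M)=\prod_{e\in M}w_e,\qquad Z=\sum_Mw(M),\qquad \Pr(M)=\frac{w(M)}{Z}.
\]

\begin{definition}
A fractional perfect matching is a function $p:E\to[0,1]$ with $\sum_{e\ni v}p_e=1$ for every vertex $v$. We denote the right side of \eqref{main} by $\cF(p)$.
\end{definition}

The function $\Lambda$ is continuous on $[0,\pi]$, with $\Lambda(0)=0$ and $\Lambda(\pi-\theta)=-\Lambda(\theta)$. We write $\Ent$ for Shannon entropy.

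\subsection{Weighted rail-yard graphs}

Fix positive integers $T$ and $K$. For $t\in[1..T]$ let $a_t\in\{L,R\}$, $b_t\in\{+1,-1\}$ and $x_t>0$. The rail-yard graph with these data has vertex set $[1..2T+1]\times[1..K]$, and is bipartite according to the parity of the abscissa. The even vertex $(2t,y)$ is joined to $(2t-1,y)$ and $(2t+1,y)$ by edges of weight 1. It is also joined by a diagonal edge of weight $x_t$ to
\[
(2t-1,y+b_t)\ \text{ if } a_t=L,\qquad (2t+1,y+b_t)\ \text{ if } a_t=R,
\]
whenever that vertex exists.

Let $J\in[0..K]$, and let $\lambda,\mu$ be partitions with at most $J$ parts, each at most $K-J$. On the left boundary, delete the vertices in the rows $\lambda_i+J+1-i$, $i\in[1..J]$. On the right boundary, keep only the vertices in the rows $\mu_i+J+1-i$, $i\in[1..J]$. The result is the rail-yard graph with boundary conditions $\lambda$ and $\mu$. We always assume that it has a perfect matching.

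Given a perfect matching, an odd vertex is a particle if it is matched to its left, and a hole if it is matched to its right. Deleted vertices count as particles on the left boundary and as holes on the right boundary. For $t\in[0..T]$, let $X_t$ be the set of rows of the particles with abscissa $2t+1$. Each even column has $K$ vertices, so $|X_t|=J$ for all $t$. Thus each $X_t$ encodes a partition inside the $J\times(K-J)$ rectangle.

\medskip
\noindent\textbf{Remark.} In \cite{BBCCR,Li} the rows are indexed by all of $\ZZ$. Our measure is theirs, conditioned on all the partitions fitting in the rectangle. Suppose that $T\leq N$ and that $\lambda,\mu$ fit in an $N\times N$ square. If no column $(a,+)$ precedes a column $(a,-)$ with the same letter $a$, the condition is vacuous once both sides of the rectangle are at least $2N$. If all such pairs of columns have $x_sx_t\leq\theta<1$, the condition fails with exponentially small probability once both sides are at least $C(\theta)N$. Indeed, by monotonicity in the boundary data, the first row and column of each partition are stochastically at most $N$ plus those for $\lambda=\mu=\emptyset$. The latter are last passage times with Bernoulli and geometric weights \cite{BBBCCV}. This remark is not used below.

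\subsection{Height functions}

The height function of a perfect matching $M$ is
\[
h_M(t,y)=|X_t\cap[1,y]|,\qquad t\in[0..T],\ y\in[0..K].
\]
We extend it to all $y\in\ZZ$ by
\begin{equation}\label{tb}
h(t,y)=y\ \text{ for } y\leq0,\qquad h(t,y)=J\ \text{ for } y\geq K.
\end{equation}

Let $h:[0..T]\times\ZZ\to\RR$ be any function, and let $\varrho(t,y)=h(t,y)-h(t,y-1)$. To each $(t,y)\in[1..T]\times\ZZ$, which we identify with the even vertex $(2t,y)$, we attach a triple $p_h=(p^0,p^+,p^-)$:
\[
\begin{array}{c|c|c|c}
(a_t,b_t)&p^0&p^+&p^-\\ \hline
(R,+)&1-\varrho(t-1,y)&h(t,y)-h(t-1,y-1)&h(t-1,y)-h(t,y)\\
(R,-)&1-\varrho(t-1,y)&h(t,y-1)-h(t-1,y-1)&h(t-1,y)-h(t,y-1)\\
(L,+)&\varrho(t,y)&1+h(t,y-1)-h(t-1,y)&h(t-1,y)-h(t,y)\\
(L,-)&\varrho(t,y)&h(t,y-1)-h(t-1,y-1)&1+h(t-1,y-1)-h(t,y)
\end{array}
\]
The three entries add up to 1. They depend on the values of $h$ at three points, which we call the faces of the vertex. For $h=h_M$ they are the indicators of the three edges at the vertex. The entry of the diagonal edge is denoted by $p^{\dg}$; it is $p^-$ if $b_t=+1$ and $p^+$ if $b_t=-1$.

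\begin{definition}
A function $h$ is admissible if $0\leq\varrho\leq1$ and $p^0,p^+,p^-\geq0$ everywhere. Let $\cH$ be the set of admissible functions that satisfy \eqref{tb} and agree at $t=0$ and $t=T$ with the heights prescribed by $\lambda$ and $\mu$.
\end{definition}

Admissibility consists of bounds on differences of two values. It is therefore preserved by convex combinations, maxima, minima, addition of constants, and the translations $h^s(t,y)=h(t,y+s)$. The difference of two admissible functions is 1-Lipschitz in each variable, and varies by at most 1 among the faces of a vertex.

By the table, the edges on the left and on the right of an odd vertex carry total values $\varrho$ and $1-\varrho$. So $h\mapsto p_h$ identifies $\cH$ with the set of fractional perfect matchings. Under this identification
\begin{equation}\label{dF}
\cF(h)=\sum_{t=1}^T\sum_{y\in\ZZ}\big[\sigma(p_h(t,y))+p_h^{\dg}(t,y)\log x_t\big],
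\qquad \sigma(p)=\frac1\pi\sum_{i\in\{0,+,-\}}\Lambda(\pi p^i).
\end{equation}
Only the rows $y\in[1..K]$ contribute. We also use \eqref{dF} for translates of elements of $\cH$ and for their convex combinations. By Lemma \ref{la}, $\sigma$ is nonnegative and concave, so $\cF$ is concave. Put $\cF^*=\max_{\cH}\cF$.

\section{Lower bound for planar bipartite graphs}\label{sect:lb}

In this section we prove \eqref{main}. We first compare two families of operators with the same commutation relation. This gives a lower bound on the number of edge colorings (Theorem \ref{tcol}), and \eqref{main} is its limit (Theorem \ref{tmain}).

Fix an integer $k\geq1$ and put
\[
q=e^{\pi\ii/(k+1)},\qquad [j]=\frac{q^j-q^{-j}}{q-q^{-1}},\qquad [j]!=[1][2]\cdots[j],\qquad \binom ij_q=\frac{[i]!}{[j]!\,[i-j]!}.
\]
Then $[0]=[k+1]=0$, and $[j]=[k+1-j]>0$ for $j\in[1..k]$. In particular,
\begin{equation}\label{one}
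\binom kj_q=1\qquad\text{for all } j\in[0..k].
\end{equation}

\subsection{Two families of operators}

Consider $\ell$ sites in a row. Let $\mathcal A$ be the complex vector space with an orthonormal basis indexed by the sequences $(S_1,\ldots,S_\ell)$ of subsets of $[1..k]$. We call the elements of $S_i$ the colors at site $i$, and $m_i=|S_i|$ the occupation number.

For a color $\alpha$ and $i\in[1..\ell-1]$, let $f_i^\alpha$ move $\alpha$ from site $i$ to site $i+1$ if $\alpha\in S_i\setminus S_{i+1}$, and send all other basis vectors to 0. Let $e_i^\alpha$ be its transpose. Let $\eta_i^\alpha$ be the diagonal operator with entries $1_{\alpha\in S_i}-1_{\alpha\in S_{i+1}}$. Define
\[
D_i^\alpha=q^{\frac12\sum_{\beta<\alpha}\eta_i^\beta-\frac12\sum_{\beta>\alpha}\eta_i^\beta},\qquad
E_i=\sum_{\alpha=1}^kD_i^\alpha e_i^\alpha,\qquad F_i=\sum_{\alpha=1}^kD_i^\alpha f_i^\alpha.
\]

Let $\mathcal B$ be the space with an orthonormal basis indexed by $(m_1,\ldots,m_\ell)\in[0..k]^\ell$. Let $\psi_i$ lower $m_i$ by one, with coefficient $\sqrt{[m_i]}$. Its transpose $\psi_i^*$ raises $m_i$ by one, with coefficient $\sqrt{[m_i+1]}$. This formula remains correct at $m_i=k$ because $[k+1]=0$. On $\mathcal B$ define
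\[
E_i=\psi_i^*\psi_{i+1},\qquad F_i=\psi_{i+1}^*\psi_i.
\]
On both spaces put $E_i^{(r)}=E_i^r/[r]!$ and $F_i^{(r)}=F_i^r/[r]!$ for $r\in[0..k]$.

\begin{lemma}\label{lcomm}
On both $\mathcal A$ and $\mathcal B$,
\begin{equation}\label{comm}
E_iF_j-F_jE_i=\delta_{ij}[m_i-m_{i+1}].
\end{equation}
\end{lemma}

\begin{proof}
We start with $\mathcal A$. Let $A_{ij}$ be $2$ if $i=j$, $-1$ if $|i-j|=1$, and $0$ otherwise. Then $e_i^\alpha$ raises $\eta_j^\alpha$ by $A_{ij}$, and $f_i^\alpha$ lowers it by $A_{ij}$. For $\alpha<\beta$ this gives
\[
e_i^\alpha D_j^\beta=q^{-A_{ij}/2}D_j^\beta e_i^\alpha,\qquad f_j^\beta D_i^\alpha=q^{-A_{ij}/2}D_i^\alpha f_j^\beta.
\]
For $\alpha>\beta$ both exponents change sign. In either case $D_i^\alpha e_i^\alpha$ commutes with $D_j^\beta f_j^\beta$. For a single color we have $e_i^\alpha f_j^\alpha-f_j^\alpha e_i^\alpha=\delta_{ij}\eta_i^\alpha$; when $|i-j|=1$ both products vanish. Hence
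\[
E_iF_j-F_jE_i=\delta_{ij}\sum_\alpha(D_i^\alpha)^2\eta_i^\alpha.
\]
Since $\eta=[\eta]$ for $\eta\in\{0,\pm1\}$, the sum telescopes to $[\sum_\alpha\eta_i^\alpha]=[m_i-m_{i+1}]$.

On $\mathcal B$, operators at different sites commute. If $|i-j|=1$, then $E_i$ and $F_j$ act on their common site by the same operator. So they commute whenever $i\neq j$. Finally,
\[
E_iF_i-F_iE_i=[m_i][m_{i+1}+1]-[m_{i+1}][m_i+1]=[m_i-m_{i+1}]
\]
by the addition formula for the sine.
\end{proof}

\begin{lemma}\label{ldiv}
Let $r\in[0..k]$.
\begin{enumerate}
\item On $\mathcal A$, the operator $F_i^{(r)}$ sends a basis vector to a sum with one term for each $r$-element subset of $S_i\setminus S_{i+1}$. The term is the basis vector obtained by moving these colors to site $i+1$, times a number of modulus one.
\item On $\mathcal B$, if $u+r\leq k$ and $v+r\leq k$, then $F_i^{(r)}$ changes $(m_i,m_{i+1})=(u+r,v)$ into $(u,v+r)$, with coefficient $\binom{u+r}{r}_q^{1/2}\binom{v+r}{r}_q^{1/2}$.
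\end{enumerate}
The same statements hold for $E_i^{(r)}$ with the two sites exchanged.
\end{lemma}

\begin{proof}
Let $P_\alpha=D_i^\alpha f_i^\alpha$. Then $P_\alpha^2=0$, and $P_\alpha P_\beta=q^2P_\beta P_\alpha$ for $\alpha<\beta$. Therefore
\[
F_i^r=\Big(\sum_{\tau}q^{-2\,\mathrm{inv}(\tau)}\Big)\sum_{\alpha_1<\cdots<\alpha_r}P_{\alpha_1}\cdots P_{\alpha_r},
\]
where $\tau$ runs over the permutations of $[1..r]$. The first factor equals $q^{-r(r-1)/2}[r]!$. This proves (1). Part (2) is immediate from the definition, and $E_i^{(r)}$ is treated in the same way.
\end{proof}

Let $n\leq\ell$. In each of the two spaces there is exactly one basis vector $\Omega$ with $m_i=k$ for $i\leq n$ and $m_i=0$ for $i>n$.

\begin{lemma}\label{lvac}
For every word $U$ in the letters $E_i$ and $F_i$, the number $\langle\Omega|U|\Omega\rangle$ is the same in $\mathcal A$ and in $\mathcal B$.
\end{lemma}

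\begin{proof}
In both spaces $E_i|\Omega\rangle=0$ and $\langle\Omega|F_i=0$ for all $i$. So a nonempty word in which every $F$ stands to the left of every $E$ has value 0, and the empty word has value 1. Any other word contains a factor $E_iF_j$. Replace this factor using \eqref{comm}. The operator $[m_i-m_{i+1}]$ then acts as a scalar which is determined by the letters to its right, and is the same in both spaces. The lemma follows by induction on the length of the word and, for a fixed length, on the number of pairs with an $E$ to the left of an $F$.
\end{proof}

\subsection{Edge colorings}

Let $\cM_k(G)$ be the set of functions $m:E\to[0..k]$ with $\sum_{e\ni v}m_e=k$ at every vertex. A coloring of $m$ assigns to each edge $e$ a set of $m_e$ colors, so that the sets at every vertex partition $[1..k]$. Let $\mathrm{Col}(m)$ be the number of colorings. Each color occupies a perfect matching, and hence
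\begin{equation}\label{Zk}
Z^k=\sum_{m\in\cM_k(G)}\mathrm{Col}(m)\prod_ew_e^{m_e}.
\end{equation}
Define
\begin{equation}\label{dPhi}
\Phi_k(m)=\prod_{v\in V}\left(\frac{[k]!}{\prod_{e\ni v}[m_e]!}\right)^{1/2}
=(k+1)^n\prod_{e\in E}\prod_{j=1}^{m_e}\Big(2\sin\frac{\pi j}{k+1}\Big)^{-1}.
\end{equation}
The second equality uses $\sum_em_e=kn$ and $\prod_{j=1}^k2\sin\frac{\pi j}{k+1}=k+1$.

\begin{theorem}\label{tcol}
If $G$ is a planar bipartite graph, then $\mathrm{Col}(m)\geq\Phi_k(m)$ for every $k\geq1$ and every $m\in\cM_k(G)$.
\end{theorem}

\begin{proof}
\emph{Step 1: a monotone drawing.} Draw $G$ in the plane with polygonal edges that have no vertical segments. By changing the drawing in a small disc around each vertex, arrange that all edges leave each white vertex towards the right and reach each black vertex from the left.

An edge $e$, traversed from white to black, then reverses its horizontal direction an even number of times. Place a new vertex at each reversal, alternately black and white. Give the pieces of $e$ the multiplicities $m_e,k-m_e,m_e,\ldots,m_e$. In a coloring, consecutive pieces carry complementary sets, so $\mathrm{Col}(m)$ does not change. By \eqref{one}, neither does $\Phi_k(m)$. We may therefore assume that every edge runs from left to right, from its white end to its black end. After a small perturbation, the vertices have distinct abscissas.

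\emph{Step 2: a word.} Take $\ell=n+|E|$ sites, start from $\Omega$, and sweep a vertical line across the drawing from left to right. At each stage, the edges that cross the line are assigned to distinct sites, in their vertical order. We call these sites active; the site of $e$ has occupation number $m_e$. Every other site is designated either full or empty, with occupation number $k$ or $0$. At the start no site is active. We use three operations.

(a) \emph{Exchanging an inactive site with a neighboring site.} Let the neighbor have occupation number $j$. If the inactive site is empty, move $j$ colors into it. If it is full, move $k-j$ colors out of it. Each move is one operator $E_i^{(r)}$ or $F_i^{(r)}$. By Lemma \ref{ldiv}, on $\mathcal A$ it exchanges the two sets of colors, up to a phase. On $\mathcal B$ its coefficient is $\binom jj_q$ or $\binom k{k-j}_q$, and both equal 1 by \eqref{one}. Thus the inactive sites can be rearranged freely, without changing the order of the active ones.

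(b) \emph{Passing a white vertex $v$.} Let $j_1,\ldots,j_d$ be the multiplicities of its edges, in vertical order. Using (a), bring one full site followed by $d-1$ empty sites to the position of $v$ among the active sites. Move $k-j_1$ colors from the first of these sites to the second, then $k-j_1-j_2$ colors from the second to the third, and so on. The $d$ sites become active. On $\mathcal A$ this produces every ordered partition of $[1..k]$ into sets of sizes $j_1,\ldots,j_d$ exactly once, with a phase. On $\mathcal B$ the coefficient is
\begin{equation}\label{vf}
\binom k{j_1}_q^{1/2}\binom{k-j_1}{j_2}_q^{1/2}\cdots=\left(\frac{[k]!}{[j_1]!\cdots[j_d]!}\right)^{1/2}.
\end{equation}

(c) \emph{Passing a black vertex $v$.} By planarity, its edges are consecutive among those that cross the line. Using (a), make their sites adjacent. Move all the colors of the last site to the previous one, and continue until they reach the first site. That site becomes full and the others become empty. On $\mathcal A$ the coefficient is a phase if the sets of colors are disjoint, and 0 otherwise. On $\mathcal B$ it is again \eqref{vf}.

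There are always enough inactive sites. Indeed, each of the $n$ white vertices uses one full site, and together they use at most $|E|$ empty sites. At the end no site is active and $n$ sites are full, and we use (a) to return to $\Omega$. Let $U$ be the product of all the operators applied.

\emph{Step 3: two evaluations.} On $\mathcal B$ we have $\langle\Omega|U|\Omega\rangle=\Phi_k(m)$. On $\mathcal A$, a nonzero term of $\langle\Omega|U|\Omega\rangle$ is a choice of partition at every white vertex such that the sets at every black vertex are disjoint. This is exactly a coloring of $m$. By Lemma \ref{lvac}, $\Phi_k(m)$ is therefore a sum of $\mathrm{Col}(m)$ complex numbers of modulus one.
\end{proof}

\begin{example}
Let $G$ be cubic, $k=3$ and $m\equiv1$. Then $[3]!=\sqrt2$. So a planar cubic bipartite graph with $2n$ vertices has at least $2^{n/2}$ proper edge colorings with three colors.
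\end{example}

\subsection{The lower bound}

\begin{theorem}\label{tmain}
Let $G$ be a planar bipartite graph with positive edge weights, and let $p$ be a fractional perfect matching of $G$. Then
\[
\log Z\geq\sum_{e\in E}\Big[p_e\log w_e+\frac1\pi\Lambda(\pi p_e)\Big].
\]
\end{theorem}

\begin{proof}
Fractional perfect matchings form a rational polytope on which $\cF$ is continuous, so we may assume that $p$ is rational. Let $k\to\infty$ through integers for which $m=kp$ is integer valued. By \eqref{Zk}, \eqref{dPhi} and Theorem \ref{tcol},
\[
\log Z\geq\sum_e\Big[p_e\log w_e-\frac1k\sum_{j=1}^{kp_e}\log\Big(2\sin\frac{\pi j}{k+1}\Big)\Big].
\]
The function $\log(2\sin\pi s)$ is integrable on $(0,1)$ and monotone near both endpoints. So the Riemann sums converge to $\int_0^{p_e}\log(2\sin\pi s)\,ds=-\frac1\pi\Lambda(\pi p_e)$.
\end{proof}

\begin{corollary}
For every fractional perfect matching $p$ of a planar bipartite graph, there is a random perfect matching with edge probabilities $p$ and entropy at least $\frac1\pi\sum_e\Lambda(\pi p_e)$.
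\end{corollary}

\begin{proof}
By Birkhoff's theorem, some random perfect matching has edge probabilities $p$. By convex duality, the largest entropy of such a matching is $\inf_w[\log Z-\sum_ep_e\log w_e]$. Now apply Theorem \ref{tmain}.
\end{proof}

\noindent\textbf{Remark.} On planar graphs, Theorem \ref{tmain} implies the Bethe bound of \cite{Sch,Gu}. The two bounds differ by $\sum_e\phi(p_e)$, where
\[
\phi(s)=\tfrac1\pi\Lambda(\pi s)+s\log s-(1-s)\log(1-s)=-\phi(1-s).
\]
The partial fraction expansion of the cotangent gives $\phi''(s)=-\sum_{j\geq1}\big(\frac1{j+s}-\frac1{j+1-s}\big)$. So $\phi$ is concave on $[0,\frac12]$ and vanishes at both ends. It is therefore nonnegative and subadditive there, and $\sum_{e\ni v}\phi(p_e)\geq0$ at every vertex.

\subsection{The case of regular graphs}

\begin{corollary}\label{creg}
A planar $d$-regular bipartite graph with $2n$ vertices has at least $\gamma_d^{\,n}$ perfect matchings, where $\gamma_d=\exp\big(\frac d\pi\Lambda(\frac\pi d)\big)$. The constants
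\[
\gamma_3=1.3813\ldots\qquad\text{and}\qquad\gamma_4=1.7916\ldots
\]
cannot be increased.
\end{corollary}

\begin{proof}
For the bound, take $w\equiv1$ and $p\equiv1/d$ in Theorem \ref{tmain}.

For sharpness, take a block of $s\times s$ fundamental domains of the hexagonal lattice if $d=3$, or of the square lattice if $d=4$. Keep the half-edges that leave the block. Join them to the corresponding half-edges of a mirror copy with the two colors exchanged. The result is a planar $d$-regular bipartite graph, with $n$ of order $s^2$.

There are $e^{O(s)}$ choices for a matching on the joining edges. The maximal entropy per dimer on the lattice is $\log\gamma_d$, and it bounds the entropy for all boundary conditions \cite{CKP}. So each choice extends to at most $\gamma_d^{\,n/2+o(n)}$ matchings of each block. The graph has at most $\gamma_d^{\,n+o(n)}$ perfect matchings.
\end{proof}

Without planarity, the optimal constants are $4/3$ and $27/16$; see \cite{Sch}.

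\subsection{The case of knot diagrams}

Let $D$ be a diagram of a knot $\mathcal K$ with $n\geq1$ crossings, and choose two adjacent regions of $D$. Let $G_D$ be the planar bipartite graph whose white vertices are the crossings and whose black vertices are the other $n$ regions. It has one edge for each corner of such a region. By Temperley's bijection, the number of perfect matchings of $G_D$ is the number $\tau(D)$ of spanning trees of the checkerboard graph. If $D$ is alternating, then $\tau(D)=\det(\mathcal K)$.

We use the state sum for the Kashaev invariant $\langle\mathcal K\rangle_N$ in the form given by Yokota \cite{Yo}, with the knot cut open between the two chosen regions. Its nonzero terms correspond to distinct elements $m\in\cM_{N-1}(G_D)$. With $\zeta=e^{2\pi\ii/N}$, the term corresponding to $m$ has modulus
\begin{equation}\label{yok}
N^n\prod_e\big|(1-\zeta)(1-\zeta^2)\cdots(1-\zeta^{m_e})\big|^{-1}.
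\end{equation}

\begin{corollary}\label{cknot}
For every $N\geq2$ we have $|\langle\mathcal K\rangle_N|\leq\tau(D)^{N-1}$. In particular, if $\mathcal K$ is alternating, then $|\langle\mathcal K\rangle_N|\leq\det(\mathcal K)^{N-1}$.
\end{corollary}

\begin{proof}
The quantity \eqref{yok} equals $\Phi_{N-1}(m)$. By Theorem \ref{tcol} and \eqref{Zk}, its sum over $m$ is at most $\tau(D)^{N-1}$.
\end{proof}

The volume conjecture \cite{Ka} states that $\frac{2\pi}N\log|\langle\mathcal K\rangle_N|\to\mathrm{vol}(\mathcal K)$ for hyperbolic knots. By Corollary \ref{cknot}, every alternating knot that satisfies it has $\mathrm{vol}(\mathcal K)\leq2\pi\log\det(\mathcal K)$. The Vol-Det conjecture \cite{ChKP} predicts this inequality, in strict form, for all alternating hyperbolic links.

\section{Limit shape for arbitrary weights and boundary conditions}\label{sect:ls}

In this section we show that Theorem \ref{tmain} is asymptotically an equality on every rail-yard graph, and we deduce the limit shape. The main result is the finite-volume estimate in Theorem \ref{tls}. Theorem \ref{tsl} gives its scaling limit.

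Throughout, $N\geq\max(T,K,2)$, and all weights $x_t$ lie in $[W^{-1},W]$ for some $W\geq1$. For $r\in[1..N]$ we define the vertical average
\[
A_rh=\frac1{2r+1}\sum_{|s|\leq r}h^s.
\]

\subsection{An upper bound for the entropy}

\begin{lemma}\label{lent}
Let $M$ be a random perfect matching with an arbitrary distribution, and let $\bar h=\EE h_M$. Then
\[
\Ent(M)+\EE\log w(M)\leq\cF(A_r\bar h)+CN^2\,\frac{\log(2r)}r.
\]
\end{lemma}

\begin{proof}
Averaging preserves $\sum_yp^{\dg}(t,y)$ for each $t$. So $\EE\log w(M)$ equals the linear part of $\cF(A_r\bar h)$, and it remains to bound $\Ent(M)$. The sets $X_t$ determine $M$, and $X_0$ and $X_T$ are deterministic. Applying the chain rule in both directions, we obtain
\begin{equation}\label{chain}
\Ent(M)\leq\frac12\sum_{t=1}^T\big[\Ent(X_t\mid X_{t-1})+\Ent(X_{t-1}\mid X_t)\big].
\end{equation}

Extend $M$ to all rows according to \eqref{tb}. Fix $t$, and cut $\ZZ$ into blocks of $s=2r+1$ consecutive rows. At most $CN/r$ blocks meet $[1..K]$. For such a block $B$, let $U$ and $V$ be the sets of odd vertices, on the left and on the right respectively, that are matched to the even vertices $(2t,y)$ with $y\in B$.

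Suppose we know the states of the two diagonal edges that cross the ends of $B$. Then $U$ and $X_{t-1}\cap B$ determine each other, and so do $V$ and $X_t\cap B$. Entropy is subadditive and decreases under conditioning. Hence the term of \eqref{chain} with index $t$, including the factor $\frac12$, is at most
\[
\sum_B(I_B+C),\qquad I_B=\tfrac12\big[\Ent(V\mid U)+\Ent(U\mid V)\big].
\]

Let $\bar p$ be the average of $p_{\bar h}(t,y)$ over $y\in B$. For $i\in\{0,+,-\}$ put
\[
\tilde p^{\,i}=\frac{s\bar p^{\,i}+1}{s+3},\qquad \alpha_i=2\sin(\pi\tilde p^{\,i}).
\]
Then $|\tilde p^{\,i}-\bar p^{\,i}|\leq C/s$ and $|\log\alpha_i|\leq C\log s$. The pair $(U,V)$ determines the edges at the even vertices of $B$. Let $\mathsf T(U,V)$ be the product of their weights, where an edge of type $i$ now has weight $\alpha_i$. Set $\mathsf T=0$ on incompatible pairs. If $Q$ is the law of $(U,V)$, with marginals $Q_1$ and $Q_2$, then Jensen's inequality gives
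\begin{equation}\label{jen}
I_B+s\sum_i\bar p^{\,i}\log\alpha_i
=\EE\log\frac{\mathsf T(U,V)\sqrt{Q_1(U)Q_2(V)}}{Q(U,V)}
\leq\log\big\langle\sqrt{Q_1},\mathsf T\sqrt{Q_2}\big\rangle\leq\log\|\mathsf T\|.
\end{equation}

All edges of type 0 lie on one side of the column. The edges of types $\pm$ lie on the other side, and their weights form an $s\times(s+1)$ bidiagonal matrix $\mathsf D$. Each minor of $\mathsf D$ has at most one nonzero term, and that term is positive. So, up to transposition and relabeling,
\[
\mathsf T=\bigoplus_{j=0}^s\alpha_0^{s-j}\,\textstyle\bigwedge^j\mathsf D.
\]
The matrix $\mathsf D\mathsf D^{\top}$ is tridiagonal Toeplitz. Hence the singular values of $\mathsf D$ are $|\alpha_++\alpha_-e^{\ii\pi j/(s+1)}|$ for $j\in[1..s]$, and
\[
\log\|\mathsf T\|=\sum_{j=1}^s\log\max\big(\alpha_0,|\alpha_++\alpha_-e^{\ii\pi j/(s+1)}|\big).
\]
This is a Riemann sum of a monotone function bounded in absolute value by $C\log s$. By Lemma \ref{lb}, it equals
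\[
s\Big[\sigma(\tilde p)+\sum_i\tilde p^{\,i}\log\alpha_i\Big]+O(\log s).
\]
Together with \eqref{jen} and Lemma \ref{la}(1), this gives $I_B\leq s\,\sigma(\bar p)+C\log s$.

Finally, $\bar p$ is the value of $p_{A_r\bar h}$ at the center of $B$. Sum over the blocks, average over the $s$ ways of cutting $\ZZ$, and sum over $t$.
\end{proof}

\subsection{Boundary values and stability}

The average $A_r\bar h$ does not have the prescribed boundary values. The next lemma restores them.

\begin{lemma}\label{lfix}
Let $g$ be admissible and satisfy \eqref{tb}. Suppose that at $t=0$ and $t=T$ it differs from the prescribed heights by at most $r$, where $1\leq r\leq N$. Then there is $g'\in\cH$ with
\[
\|g'-g\|_\infty\leq4r,\qquad \cF(g')\geq\cF(g)-CNr\log(eWN/r).
\]
\end{lemma}

\begin{proof}
Fix any $h\in\cH$. Up to a constant, $p^+(t,y)$ is the increment from a face in column $t-1$ to a face in column $t$. Join these two faces by a link. The links form disjoint paths from $t=0$ to $t=T$. These paths are vertical translates of each other, with steps in $\{-1,0,1\}$. Each even vertex corresponds to exactly one link.

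Let $B$ be the function with $B(0,\cdot)=h(0,\cdot)$ and $p_B^+\equiv0$. Each $B(t,\cdot)$ is a translate of $h(0,\cdot)$ plus a constant, so $B$ is admissible. Along each path, $h-B$ and $d=g-B$ are nondecreasing, with increments $p_h^+$ and $p_g^+$. Therefore $B\leq h$ and $d\geq-r$.

Replace $g$ by $\max(g,B)=g+d_-$, where $d_-=\max(-d,0)$. This moves each value of $g$ towards $h$, by at most $r$, and never past $h$. In particular it preserves \eqref{tb} and the hypothesis of the lemma. We estimate the change in $\cF$.

A vertex whose triple changes lies in a row of $[1..K]$ and has a face with $d<0$. So $d\in[-r,1]$ at both ends of its link. Along one path, the sum of $p_g^+$ over such vertices is at most $r+1$, and at most $CN$ paths are involved. By Lemma \ref{la}(1) and concavity of $s\log(e/s)$, the sum of $\sigma(p_g)$ over these vertices is at most $CNr\log(eN/r)$. The new values of $\sigma$ are nonnegative.

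For the linear part, note that $\sum_yp^{\dg}(t,y)$ changes by $\pm(\Delta_t-\Delta_{t-1})$, where $\Delta_t=\sum_yd_-(t,y)$. The sequence $\Delta_t$ is nonincreasing and lies in $[0,Nr]$. So the linear part changes by at most $Nr\log W$.

After this step, $g\geq h$ at $t=0$. Next take the minimum with the function that equals $h$ at $t=0$ and has $p^-\equiv0$. Then do the same with the two functions that equal $h$ at $t=T$: take the minimum with the one that has $p^+\equiv0$, and the maximum with the one that has $p^-\equiv0$. Each of these steps obeys the same estimates, and the result lies in $\cH$.
\end{proof}

The function $\sigma$ vanishes on the boundary of the simplex, so $\cF$ is not strictly concave. Vertical translations nevertheless force near-maximizers to be close to each other.

\begin{proposition}\label{pstab}
Let $h_1,h_2\in\cH$ satisfy $\cF(h_1),\cF(h_2)\geq\cF^*-\eta$. If $\|h_1-h_2\|_\infty\geq\epsilon N$ with $0<\epsilon\leq1$, then
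\[
\eta\geq c\epsilon^6N^2-CN/\epsilon.
\]
\end{proposition}

\begin{proof}
Put $u=h_1-h_2$; we may assume that $\max u\geq\epsilon N$. Let $\delta=\epsilon/100$ and $r=\lfloor\delta N\rfloor$. We may also assume that $\delta r\geq20$, since otherwise the asserted lower bound is negative.

\emph{Step 1: smoothing.} For $|s|\leq r$ and $\theta\in[r,2r]$ let
\[
f_s=\max(h_2,h_1^s-\theta),\qquad g_s=\min(h_1,h_2^{-s}+\theta).
\]
A translation by $s$ changes an admissible function by at most $r$. So $f_s=h_2$ and $g_s=h_1$ wherever $u=0$, and both functions lie in $\cH$. Moreover $f_s+(g_s)^s=h_2+h_1^s$.

Consider a vertex at whose faces $h_1^s-h_2-\theta$ does not change sign. There the triples of $f_s$ and $(g_s)^s$ are those of $h_2$ and $h_1^s$, in some order. Only $CN^2$ vertices can have a sign change, and each has one for a set of $\theta$ of length at most 1. So we can choose $\theta=\theta_s$ with at most $CN^2/r$ such vertices. Since $\cF$ is translation invariant,
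\[
\cF(f_s)+\cF(g_s)\geq2\cF^*-2\eta-CN^2/r.
\]
By concavity, the same bound holds for the averages $f$ and $g$ of $f_s$ and $g_s$ over $s$. Since $\cF(\frac{f+g}2)\leq\cF^*$, we obtain
\begin{equation}\label{gap}
\sum_{t,y}\Big[\sigma\Big(\frac{p_f+p_g}2\Big)-\frac{\sigma(p_f)+\sigma(p_g)}2\Big]\leq\eta+\frac{CN}\epsilon.
\end{equation}
Every term on the left is nonnegative.

Let $v=A_ru$ and $\xi=p_{A_rh_1}-p_{A_rh_2}$. Then $|v-u|\leq r$, and each entry of $\xi$ is $\frac1r$-Lipschitz in $y$. Wherever $u\geq3r$, we have $f_s=h_1^s-\theta_s$ and $g_s=h_2^{-s}+\theta_s$ for all $s$. Hence $p_f-p_g=\xi$ at every vertex whose faces satisfy $u\geq3r$.

\emph{Step 2: vertices where all three entries differ.} Let
\[
\mathsf m(t)=\max_{y\in[0..K]}\big(v(t,y)-\delta y\big).
\]
Then $\mathsf m(0)=0$, $\max_t\mathsf m(t)\geq0.98\,\epsilon N$, and $|\mathsf m(t)-\mathsf m(t-1)|\leq1$. Consider the last passage of $\mathsf m$ from below $\epsilon N/2$ to its maximum. Increments smaller than $3\delta$ contribute at most $0.03\,\epsilon N$ to it. So at least $0.45\,\epsilon N$ values of $t$ satisfy
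\[
\mathsf m(t)\geq\epsilon N/2,\qquad \mathsf m(t)-\mathsf m(t-1)\geq3\delta.
\]

Fix such a $t$, and let $y_t$ be a maximizer. We have $|v|\leq r$ at $y=0$ and $y=K$, so $0<y_t<K$. By maximality,
\[
v(t,y_t)-v(t,y_t-1)\geq\delta\geq v(t,y_t+1)-v(t,y_t),\qquad v(t,y_t)-v(t-1,y_t)\geq3\delta.
\]
Both the vertical and the horizontal increments of $v$ are $\frac1r$-Lipschitz in $y$. In particular, the vertical increments in columns $t-1$ and $t$ differ by at most $1/r$. Up to sign, $\xi^0$ is a vertical increment of $v$ and $\xi^{\dg}$ is a horizontal one. Hence, for $|y-y_t|\leq\delta r/4$,
\[
\delta/2\leq|\xi^0(t,y)|\leq3\delta/2,\qquad |\xi^{\dg}(t,y)|\geq5\delta/2.
\]
The entries of $\xi$ add up to 0, so the third one has absolute value at least $\delta$.

At the faces of these vertices, $u\geq\epsilon N/2-3r\geq3r$. By Lemma \ref{la}(2), each of these vertices contributes at least $c\delta^3$ to \eqref{gap}. There are at least $c\,\epsilon N\cdot\delta r$ of them, so the left side of \eqref{gap} is at least $c\epsilon^6N^2$.
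\end{proof}

\subsection{Limit shape}

\begin{theorem}\label{tls}
There are absolute constants $c,C>0$ with the following property. Consider a rail-yard graph with $T,K\leq N$ and $N\geq2$, with any sequences $(a_t)$ and $(b_t)$, any weights $x_t\in[W^{-1},W]$, and any boundary conditions $\lambda,\mu$ that admit a perfect matching. Let $h^*$ maximize the concave function $\cF$ on $\cH$. Then
\begin{equation}\label{fe}
0\leq\log Z-\cF(h^*)\leq CN^{3/2}\log(NW),
\end{equation}
and for every $\epsilon\in(0,1]$,
\begin{equation}\label{ld}
\Pr\big(\|h_M-h^*\|_\infty\geq\epsilon N\big)\leq\exp\big(CN^{3/2}\log(NW)-c\epsilon^6N^2\big).
\end{equation}
\end{theorem}

\begin{proof}
The first inequality in \eqref{fe} is Theorem \ref{tmain}.

Let $\mathcal E$ be a nonempty set of perfect matchings, and let $M$ have the law $\Pr(\,\cdot\mid\mathcal E)$. Then
\[
\Ent(M)+\EE\log w(M)=\log Z+\log\Pr(\mathcal E).
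\]
Let $\bar h=\EE h_M$ and $r=\lfloor\sqrt N\rfloor$. We correct the boundary values of $A_r\bar h$, first at the top and bottom.

The function $\min(y,J)$ is concave and dominates $\bar h$, so it dominates $A_r\bar h$. Let $B(t,y)=\max(0,y-K+J)$ for $y\in[0..K]$, extended by \eqref{tb}. This function is admissible, lies below $\bar h$, and is convex in $y$ on $[0..K]$. Hence $g=\max(A_r\bar h,B)$ satisfies \eqref{tb}, lies within $r$ of $\bar h$, and differs from $A_r\bar h$ in at most $Cr$ rows. Thus
\[
|\cF(g)-\cF(A_r\bar h)|\leq CNr\log(eW).
\]
By Lemmas \ref{lent} and \ref{lfix}, there is $g'\in\cH$ with
\begin{equation}\label{key}
\|g'-\bar h\|_\infty\leq5\sqrt N,\qquad \log Z+\log\Pr(\mathcal E)\leq\cF(g')+CN^{3/2}\log(NW).
\end{equation}
Taking $\mathcal E$ to be the set of all perfect matchings proves \eqref{fe}.

In proving \eqref{ld} we may assume that $N$ is large and $\epsilon\geq N^{-1/12}$, since otherwise the right side exceeds 1. Fix a face $(t,y)$ and a sign, and let $\mathcal E$ be the event $\pm(h_M-h^*)(t,y)\geq\epsilon N$. If it is nonempty, then the function $g'$ in \eqref{key} satisfies $\|g'-h^*\|_\infty\geq\epsilon N/2$. By Proposition \ref{pstab} and Theorem \ref{tmain},
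\[
\cF(g')\leq\cF^*-c\epsilon^6N^2+CN/\epsilon\leq\log Z-c\epsilon^6N^2+CN^{3/2}.
\]
Insert this into \eqref{key}, and sum over the $CN^2$ choices of face and sign.
\end{proof}

For fixed $W$, \eqref{ld} gives $\|h_M-h^*\|_\infty=O(N^{11/12}\log N)$ with high probability. We do not expect this exponent to be optimal. The estimate gives $\|h_M-h^*\|_\infty=o(N)$ as long as $\log W=o(\sqrt N)$.

\begin{example}
If every column has type $(L,-)$, then $Z=s_{\lambda/\mu}(x_1,\ldots,x_T)$. So \eqref{fe} determines the logarithm of a skew Schur polynomial at arbitrary positive values of the variables, with error $O(N^{3/2}\log(NW))$. For $\mu=\emptyset$, the leading term can also be expressed through the spherical integrals of \cite{GZ}.
\end{example}

\subsection{Scaling limit}

Let $\Xi=\{L,R\}\times\{\pm1\}\times[W^{-1},W]$, with elements $\omega=(a,b,x)$, and let $\omega_t=(a_t,b_t,x_t)$.

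\begin{assumption}\label{ap}
We have a sequence of rail-yard graphs with $T=N\to\infty$ and fixed $W$, such that:
\begin{enumerate}
\item $K/N\to\kappa$ and $J/N\to\nu$, where $0<\nu<\kappa<\infty$;
\item the left and right boundary heights, rescaled by $N$, converge to functions $\beta_0$ and $\beta_1$ on $[0,\kappa]$;
\item the measures $\frac1N\sum_t\delta_{(t/N,\omega_t)}$ converge weakly to a measure $\Pi$ on $[0,1]\times\Xi$.
\end{enumerate}
\end{assumption}

Condition (3) holds for piecewise periodic, quasi-periodic and slowly varying data, and almost surely for stationary random data.

\begin{definition}
A profile is a pair $(H,j)$, where $H$ is a Lipschitz function on $[0,1]\times[0,\kappa]$ and $j(t,\omega,y)$ is measurable, with the following properties. First,
\[
H(0,\cdot)=\beta_0,\qquad H(1,\cdot)=\beta_1,\qquad H(t,0)=0,\qquad H(t,\kappa)=\nu.
\]
Second, let $\varrho_\omega=\partial_yH$ if $a=R$ and $\varrho_\omega=1-\partial_yH$ if $a=L$. Then almost everywhere
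\begin{equation}\label{prof}
0\leq j\leq\varrho_\omega\leq1,\qquad H(t,y)=H(0,y)-\int_{[0,t]\times\Xi}b\,j(\cdot,\cdot,y)\,d\Pi.
\end{equation}
The value of a profile is
\[
\cS(H,j)=\int_0^\kappa\!\!\int\big[\sigma(1-\varrho_\omega,\,j,\,\varrho_\omega-j)+j\log x\big]\,d\Pi\,dy.
\]
\end{definition}

\begin{theorem}\label{tsl}
Under Assumption \ref{ap}, $\cS$ attains its maximum, and all maximizing profiles have the same first component $H^*$. Moreover $N^{-2}\log Z\to\max\cS$, and $N^{-1}h_M(\lfloor Nt\rfloor,\lfloor Ny\rfloor)$ converges to $H^*(t,y)$ uniformly, in probability.
\end{theorem}

\begin{proof}
We apply the earlier results with $N$ replaced by a fixed multiple of $N$.

\emph{Step 1: upper bound.} Let $h_N^*$ maximize $\cF$. Along a subsequence, its rescaling converges uniformly to a Lipschitz function $H$, and
\[
N^{-2}\sum_{t,y}p^{\dg}(t,y)\,\delta_{(t/N,\omega_t,y/N)}\longrightarrow j\,d\Pi\,dy
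\]
weakly, for some $j$ with values in $[0,1]$. The average of $p^0(t,\cdot)$ over a macroscopic interval is determined by a height increment. So it converges to the average of $1-\varrho_\omega$, uniformly in $t$. It follows that $(H,j)$ is a profile. Apply Jensen's inequality to $\sigma$ on each cell of a finite partition of $[0,1]\times\Xi\times[0,\kappa]$ whose cells have null boundaries, and then refine the partition. Along the subsequence this gives $\limsup N^{-2}\cF^*\leq\cS(H,j)$.

\emph{Step 2: approximation.} Let $(H,j)$ be any profile. We construct $g_N\in\cH$ whose rescalings converge to $H$, with $\liminf N^{-2}\cF(g_N)\geq\cS(H,j)$. We first make three modifications. Each preserves \eqref{prof} and the values of $H$ at $y=0$ and $y=\kappa$, and changes $H$ and $\cS$ arbitrarily little.

First, let $P^D$ and $P^N$ be the Dirichlet and Neumann heat operators on $[0,\kappa]$, at a small time. Apply $P^D$ to $j$ and to $H-\nu y/\kappa$. Then $\partial_yH$ becomes $P^N\partial_yH$. The kernels satisfy $0\leq P^D\leq P^N$, so the inequalities in \eqref{prof} persist. Now $j$ vanishes at $y=0$ and $y=\kappa$, and all its $y$-derivatives are bounded. In particular $\partial_yH$ is Lipschitz in $t$.

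Second, mix in a small multiple of the pair $(\nu y/\kappa,0)$. Then $j+\eta\leq\varrho_\omega\leq1-\eta$ for some $\eta>0$.

Third, take a fine continuous partition of unity $(\varphi_i)$ on $[0,1]\times\Xi$. Replace $j$ by
\[
\sum_i\varphi_i\,\frac{\int\varphi_i\,j\,d\Pi}{\int\varphi_i\,d\Pi},
\]
with $0/0=0$, and redefine $H$ by \eqref{prof}. Then $j$ and $\partial_yj$ are continuous in all variables, and the inequalities hold everywhere with $\eta/2$ in place of $\eta$.

For $y\in[0..K]$ put $\hat y=\kappa y/K$ and
\[
g(t,y)=NH(0,\hat y)-\sum_{s=1}^tb_s\,j(s/N,\omega_s,\hat y)+(J-\nu N)\frac yK.
\]
Extend $g$ by \eqref{tb}. The entries $p_g^{\dg}$ are values of $j$, and by Assumption \ref{ap}(3) the vertical increments of $g$ converge uniformly to $\partial_yH$. So $g$ is admissible for large $N$, and $N^{-2}\cF(g)\to\cS(H,j)$. At $t=0$ and $t=T$ it differs from the prescribed heights by at most $\epsilon N$, where $\epsilon$ can be made arbitrarily small. Lemma \ref{lfix} corrects this at a cost $O(\epsilon\log(1/\epsilon)N^2)$. A diagonal argument gives $g_N$.

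\emph{Step 3: conclusion.} Steps 1 and 2 show that $\cS$ attains its maximum and that $N^{-2}\cF^*\to\max\cS$. If $(H,j)$ is a maximizer, then $\cF(g_N)=\cF^*-o(N^2)$. By Proposition \ref{pstab}, $\|g_N-h_N^*\|_\infty=o(N)$. So the rescaling of $h_N^*$ converges to $H$, and $H$ is unique. The remaining statements follow from Theorem \ref{tls}.
\end{proof}

\appendix
\section{Technical Results}\label{sect:AA}

In this appendix $p$ and $p'$ are triples of nonnegative numbers with sum 1.

\begin{lemma}\label{la}
The function $\sigma$ is concave and nonnegative, and it vanishes when an entry vanishes. Moreover:
\begin{enumerate}
\item With $\chi(s)=s\log(e/s)$, we have $|\sigma(p)-\sigma(p')|\leq C\chi(\|p-p'\|_\infty)$. In particular $\sigma(p)\leq C\chi(p^i)$ for each $i$.
\item If $|p^i-p'^{\,i}|\geq\delta$ for all three $i$, then $\sigma\big(\frac{p+p'}2\big)-\frac12\sigma(p)-\frac12\sigma(p')\geq c\delta^3$.
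\end{enumerate}
\end{lemma}

\begin{proof}
The vanishing follows from $\Lambda(\pi-\theta)=-\Lambda(\theta)$. Part (1) follows by integrating $|\log(2\sin s)|$.

Let $c_i=\cot(\pi p^i)$. In the coordinates $(p^+,p^-)$, the Hessian of $\sigma$ is
\[
-\pi\begin{pmatrix}c_++c_0&c_0\\ c_0&c_-+c_0\end{pmatrix}.
\]
The three angles add up to $\pi$. So the diagonal entries of the matrix are positive, and its determinant is $c_+c_-+c_0c_++c_0c_-=1$. Thus $\sigma$ is concave, and hence nonnegative.

In the setting of (2), all entries are at least $\delta/4$ on the middle half of the segment from $p$ to $p'$. There the matrix has trace at most $C/\delta$, so its smaller eigenvalue is at least $c\delta$. If the segment is parametrized by $[0,1]$, the second derivative of $\sigma$ is therefore at most $-c\delta^3$ on the middle half. This proves (2).
\end{proof}

\begin{lemma}\label{lb}
Suppose that all entries of $p$ are positive, and let $\alpha_i=2\sin(\pi p^i)$. Then
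\[
\frac1\pi\int_0^\pi\log\max\big(\alpha_0,|\alpha_++\alpha_-e^{\ii\varphi}|\big)\,d\varphi=\sigma(p)+\sum_ip^i\log\alpha_i.
\]
\end{lemma}

\begin{proof}
By Jensen's formula, the left side is the logarithmic Mahler measure of $\alpha_0z_1+\alpha_++\alpha_-z_2$. The $\alpha_i$ are the sides of a triangle with opposite angles $\pi p^i$. The identity is then the formula of Cassaigne and Maillot \cite{Ma}.
\end{proof}

\end{document}
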